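\documentclass{amsart}
\usepackage[parfill]{parskip}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{introA}{Theorem \ref{rescaling}}
\newtheorem*{introB}{Theorem \ref{building}}
\newtheorem*{introC}{Theorem \ref{median}}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Xhat}{\hat X}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\down}{{\downarrow}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}

\title{Rescaling and embedding CAT(0) cube complexes}
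\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Assouad--Nagata dimension; CAT(0) cube complexes; median spaces; Euclidean buildings; products of trees}
\subjclass[2020]{20F65; 20F69; 54F45; 30L05}

\begin{document}

\begin{abstract}
We show that every rescaling of a $D$-dimensional CAT(0) cube complex is isometric to a CAT(0) cube complex of dimension at most $D$, up to an additive error depending only on $D$. We also construct bi-Lipschitz embeddings of the vertex set into a Euclidean building of dimension $D$ and into a finite product of trees. The latter answers a question of Davies and Petyt. As an application we sharpen Wright's bound on the asymptotic dimension: every median metric space of rank $D$ has Assouad--Nagata dimension and Lipschitz dimension at most $D$.
\end{abstract}

\maketitle

\section*{Introduction}

The simplest CAT(0) cube complexes of dimension $D$ are the products of $D$ trees, and one would like to know how much of their large-scale geometry is shared by the others. Wright \cite{Wr} showed that the bound on the asymptotic dimension is shared. He proved that for every $\eps>0$ a $D$-dimensional CAT(0) cube complex $X$ admits an $\eps$-Lipschitz cobornologous map to a CAT(0) cube complex of dimension at most $D$, and deduced that $X$ has asymptotic dimension at most $D$.

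His map is a composition in which each factor multiplies the upper estimate for distances by $l/(l+1)$ and the lower estimate by $1/(l+1)$, where $l=3^{D-1}D$. For $D\geq2$ the two estimates drift apart as $\eps\to0$, so they do not bound the Assouad--Nagata dimension, which requires linear control. A second proof that the asymptotic dimension is finite was given by Arzhantseva, Niblo, Wright and Zhang \cite{ANWZ}. It does have linear control, as observed by Lang, Stadler and Urech \cite{LSU} (see also \cite{BCGO}), but it does not give the bound $D$.

In this paper we close the gap between the two estimates, up to an additive constant. Cube complexes carry the $l^1$ path metric and need not be locally finite.

\begin{introA}
For each $D$ there is a constant $A_D$ with the following property. If $X$ is a CAT(0) cube complex of dimension at most $D$ and $\eps>0$, then there are a CAT(0) cube complex $\Xhat$ of dimension at most $D$ and a map $f:X\to\Xhat$ with $A_D$-dense image such that, for all $x,y\in X$,
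$$\eps\, d(x,y)-A_D\ \leq\ d(f(x),f(y))\ \leq\ \eps\, d(x,y).$$
\end{introA}

One can also try to explain the dimension bound by embedding $X$ in a standard space of dimension $D$. A product of $D$ trees will not serve: Bader, Bensaid and Petyt \cite{BBP} show that some $2$-dimensional right-angled Artin groups do not embed quasi-isometrically in a product of two trees. We show that a building does. For products of $3$-regular trees, embeddings into buildings of equal rank are due to Bensaid and Nguyen \cite{BN}, following work of Fisher and Whyte \cite{FW} on symmetric spaces.

\begin{introB}
Let $X$ be a CAT(0) cube complex of dimension at most $D$. Then for some field $\F$ there is a map $\iota$ from the vertices of $X$ to the vertices of the Bruhat--Tits building of $SL_{D+1}(\F((t)))$ such that, in the edge-path metrics,
$$\tfrac1D\, d(x,y)\leq d(\iota(x),\iota(y))\leq d(x,y).$$
\end{introB}

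The building has dimension $D$, and the example $X=\R^D$ shows that this cannot be lowered.

Trees do suffice if we allow more of them. Chepoi and Hagen \cite{CH}, and in dimension two Davies and Petyt \cite{DP}, constructed CAT(0) cube complexes of bounded degree with no isometric embedding in a finite product of trees. Davies and Petyt asked whether some complex of bounded degree has no quasi-isometric embedding in such a product \cite[Question 2]{DP}. Part (2) of the next theorem shows that there is none, and that only the dimension needs to be bounded. We state the theorem for median metric spaces of finite rank, a class which contains the finite-dimensional CAT(0) cube complexes and their asymptotic cones.

\begin{introC}
Let $M$ be a median metric space of rank at most $D$.
\begin{enumerate}
\item The Assouad--Nagata and Lipschitz dimensions of $M$ are at most $D$. Both equal $D$ if $M$ is a CAT(0) cube complex of dimension $D$.
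\item $M$ has a bi-Lipschitz embedding in a product of $10^{D-1}(D!)^2$ real trees, with distortion bounded in terms of $D$.
\item If $M$ is connected then it is roughly isometric to a CAT(0) cube complex of dimension at most $D$, with constants depending only on $D$.
\end{enumerate}
\end{introC}

Here a rough isometry is a quasi-isometry with multiplicative constant $1$. Bowditch \cite{Bo1} obtained median-preserving embeddings in finite products of real trees under the additional hypothesis that the walls are finitely colourable; ours do not preserve medians. We do not determine the least number of trees or the least value of $A_D$, and our trees and buildings are not in general locally finite.

\medskip

The strategy throughout is to regard a vertex as a downset of width at most $D$ in the poset of hyperplanes, and to prove each statement for arbitrary posets. Section \ref{sec:prelim} sets this up and recalls Wright's rank function, which drives two of our inductions. In section \ref{sec:rescaling} we choose a set of hyperplanes which meets each such downset in a prescribed proportion, up to bounded error, and deduce Theorem \ref{rescaling} using Wright's projection theorem. In section \ref{sec:building} we turn downsets into lattices by means of a generic nilpotent operator. The covers that this provides are used in section \ref{sec:trees} to construct the maps to trees. In section \ref{sec:median} we pass to median spaces by a limiting argument.

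\section{Preliminaries}\label{sec:prelim}

In this section we fix notation and translate the geometry into the language of posets. We refer to \cite{R,Wr} for background. Throughout, $D\geq1$.

Let $X$ be a CAT(0) cube complex with a base vertex, and let $H$ be its set of hyperplanes. We identify each vertex $x$ with the finite set of hyperplanes separating it from the base vertex, so that $d(x,y)=|x\triangle y|$. The map $x\mapsto\one_x$ extends affinely over the cubes to a map $X\to l^1(H)$. We write $\|\cdot\|$ for the $l^1$-norm.

\begin{thm}[Wright's projection theorem, {\cite[Section 3]{Wr}}]\label{projection}
The map $X\to l^1(H)$ is an isometric embedding. There is a $1$-Lipschitz retraction from the set of finitely supported functions $H\to[0,1]$ onto its image.
\end{thm}

For each $S\subseteq H$ there is a quotient CAT(0) cube complex $X_S$ with hyperplanes $S$, whose dimension is at most that of $X$. The quotient map $\pi(x)=x\cap S$ takes the vertices of $X$ onto those of $X_S$ and preserves medians.

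All our posets $P$ will have the property that $\down h=\{g\in P:g\leq h\}$ is finite for each $h$. A \emph{downset} is a subset which contains $\down h$ whenever it contains $h$. The \emph{width} of a finite set $x\subseteq P$ is the largest size of an antichain in $x$, and its \emph{height} $\hgt(x)$ is the largest size of a chain. By Dilworth's theorem \cite{Di} a finite set of width $k$ can be partitioned into $k$ chains.

\begin{defn}
Let $\I_k(P)$ be the set of finite downsets of $P$ of width at most $k$, with metric $d(x,y)=|x\triangle y|$. We say that $P$ has \emph{flatness at most $k$} if no element lies strictly above all the members of an antichain of size $k+1$.
\end{defn}

Flatness at most $0$ means that $P$ is an antichain. For $k\geq1$, flatness at most $k$ means that $\down h\in\I_k(P)$ for all $h$. Flatness does not increase on passing to a subposet $Q$, and $x\mapsto x\cap Q$ maps $\I_k(P)$ to $\I_k(Q)$.

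Order $H$ by putting $g<h$ if $g$ separates $h$ from the base vertex. Each vertex is a downset in which any two incomparable hyperplanes cross. So if $X$ has dimension at most $D$, then its vertex set is a metric subspace of $\I_D(H)$, and $H$ has flatness at most $D$.

Flatness and the following rank function were introduced for hyperplanes in \cite[Section 2]{Wr}. Lemma \ref{rank} is a poset version of observations made there.

\begin{defn}
Fix $k\geq1$. Let $P_{\geq0}=P$, and let $P_{\geq n+1}$ consist of the elements lying strictly above all members of some antichain of size $k$ in $P_{\geq n}$. The elements of $P_n=P_{\geq n}\setminus P_{\geq n+1}$ have \emph{$k$-rank} $n$.
\end{defn}

The sets $P_{\geq n}$ are upward closed and, by induction, nested. Their intersection is empty because each $\down h$ is finite. Hence the sets $P_n$ partition $P$.

\begin{lemma}\label{rank}
Let $n\geq0$.
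\begin{enumerate}
\item $P_n$ has flatness at most $k-1$.
\item If $h\in P_n$ and $m<n$, then $\down h$ meets $P_m$.
\item If $x\in\I_k(P)$, $h\in x\cap P_n$ and $m\leq n-2$, then $x\cap P_m=\down h\cap P_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element above an antichain of size $k$ in $P_n$ lies in $P_{\geq n+1}$, which gives (1). For (2), take a minimal element of $\down h\cap P_{\geq m}$. For (3), let $A\subseteq P_{\geq n-1}$ be an antichain of size $k$ below $h$, and let $g\in x\cap P_m$. As $x$ has width at most $k$, the element $g$ is comparable with some $a\in A$. We cannot have $g\geq a$, since $P_{\geq n-1}$ is upward closed. Thus $g<a<h$. The other inclusion holds as $x$ is a downset.
\end{proof}

It will be convenient to treat even and odd ranks separately. A \emph{parity class} of $P$ is a subposet $E=\bigsqcup_{n\geq0}E_n$, where either $E_n=P_{2n}$ for all $n$ or $E_n=P_{2n+1}$ for all $n$. Writing $E_{<n}=\bigcup_{m<n}E_m$, part (3) of the lemma gives
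\begin{equation}\label{past}
x\cap E_{<n}=\down h\cap E_{<n}\qquad\text{whenever }x\in\I_k(P)\text{ and }h\in x\cap E_n.
\end{equation}

\section{The rescaling theorem}\label{sec:rescaling}

In this section we prove Theorem \ref{rescaling}. Most of the work concerns a single step of moderate ratio, so until the proof of the theorem we fix $D$ and $\eps\in[\frac14,\frac12]$.

\begin{defn}
A map $\psi$ from $\I_D(P)$ to the finitely supported real functions on some set is \emph{slow} if $\psi(\emptyset)=0$ and, whenever $x\subseteq y$,
$$\psi(x)\leq\psi(y)\ \text{ pointwise}\qquad\text{and}\qquad\|\psi(y)\|-\|\psi(x)\|\leq\eps|y\setminus x|.$$
\end{defn}

A slow map is non-negative, so the difference of norms above equals $\|\psi(y)-\psi(x)\|$. Passing from $x$ to $y$ through $x\cap y$, we see that slow maps are $\eps$-Lipschitz. If $\psi$ is slow then so is $\min(\psi,1)$. If $P$ is partitioned into subposets $c$, with a slow map $\psi_c$ on each $\I_D(c)$, then $x\mapsto\sum_c\psi_c(x\cap c)$ is slow.

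\begin{defn}
A \emph{$C$-rounding} of $P$ consists of a subset $S\subseteq P$ and a slow map $\psi:\I_D(P)\to l^1(S)$ such that, for all $x\in\I_D(P)$,
$$\psi(x)\leq\one_{x\cap S}\qquad\text{and}\qquad\|\psi(x)\|\geq\max\{|x\cap S|,\eps|x|\}-C.$$
\end{defn}

For a $C$-rounding, both $|x\cap S|$ and $\eps|x|$ lie between $\|\psi(x)\|$ and $\|\psi(x)\|+C$. Therefore
\begin{equation}\label{disc}
\bigl||x\cap S|-\eps|x|\bigr|\leq C\qquad\text{and}\qquad\|\one_{x\cap S}-\psi(x)\|\leq C.
\end{equation}

We will construct roundings by induction on flatness. The idea is that by \eqref{past} an element of $E_n$ knows the error made in $E_{<n}$, and can correct it. To organise this we divide $E$ into blocks.

Suppose that $P$ has flatness at most $k$, where $1\leq k\leq D$, and let $E$ be a non-empty parity class for the $k$-rank. The \emph{history} of $h\in E_n$ is $z(h)=\down h\cap E_{<n}\in\I_D(E)$. It determines $n$, by Lemma \ref{rank}(2). A \emph{block} $c$ is a class of elements of $E$ having the same history, which we denote by $z(c)$. Applying \eqref{past} to $x=\down h$ gives
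\begin{equation}\label{ancestor}
z(g)=z(h)\cap E_{<m}\qquad\text{whenever }g\in E_m,\ h\in E\text{ and }g\leq h.
\end{equation}
So if $c\subseteq E_n$ is a block and $m<n$, then the non-empty set $z(c)\cap E_m$ lies in a single block $c_m$, whose history is $z(c)\cap E_{<m}$. Declaring $c_{n-1}$ to be the parent of $c$ makes the blocks into a tree with root $E_0$, in which $c_0,\dots,c_{n-1}$ are the ancestors of $c$. If $c'$ is a child of $c$ then $z(c')=z(c)\cup y$, where $y=z(c')\cap c\in\I_D(c)$. If $g\leq h$ in $E$, then by \eqref{ancestor} the block of $g$ is equal to, or an ancestor of, the block of $h$.

\begin{prop}\label{rounding}
For $0\leq k\leq D$, every poset $P$ of flatness at most $k$ has a $C_k$-rounding, where $C_k=D(320D^2)^k$.
\end{prop}

\begin{proof}
If $k=0$ then $|x|\leq D$ for all $x\in\I_D(P)$, and we take $S=\emptyset$ and $\psi=0$. Now let $k\geq1$, and put $C=C_{k-1}$ and $W=(4D+1)C$. We will find a $32DW$-rounding of each parity class $E$. The sum of the two is a $64DW$-rounding of $P$, and $64DW\leq C_k$.

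\emph{Step 1: the construction.} Working outwards from the root, we define for each block $c$ the set $S\cap c$ and a slow map $\psi_c:\I_D(c)\to l^1(S)$. For $y\in\I_D(c)$ we record two errors,
$$e_c(y)=\one_{y\cap S}-\psi_c(y),\qquad\omega_c(y)=\eps|y|-\|\psi_c(y)\|.$$
For $x\in\I_D(E)$ we let $\psi(x)=\sum_c\psi_c(x\cap c)$, and define $e(x)$ and $\omega(x)$ by the corresponding sums. Thus $e(x)=\one_{x\cap S}-\psi(x)$ and $\omega(x)=\eps|x|-\|\psi(x)\|$.

Suppose that the ancestors of $c$ have been dealt with. Then $b=e(z(c))$ is defined. We assume inductively that $b\geq0$; at the root $b=0$. Put $\beta=\|b\|$.

Let $B=\{h\in c:\hgt(\down h\cap c)\leq4C\}$ and $Q=c\setminus B$. For $y\in\I_D(c)$ we have $|y\cap B|\leq4CD$. If $y$ contains some $h\in Q$ then $|y\cap B|\geq4C$, since the first $4C$ elements of a longest chain in $\down h\cap c$ lie in $B$. By Lemma \ref{rank}(1) and induction, $Q$ has a $C$-rounding $(S',\psi')$. The function
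$$u(y)=\eps|y|-\|\psi'(y\cap Q)\|$$
is non-decreasing on $\I_D(c)$, as $\psi'$ is slow, and takes values in $[0,W]$. Define
$$S\cap c=\begin{cases}S'\cup B&\text{if }\beta<2W,\\ S'&\text{if }\beta\geq2W,\end{cases}
\qquad\psi_c(y)=\psi'(y\cap Q)+\min\{u(y),\beta\}\,\frac b\beta,$$
where $b/\beta$ is read as $0$ if $\beta=0$. The map $\psi_c$ is monotonic, and its norm increases no faster than $\|\psi'(y\cap Q)\|+u(y)=\eps|y|$. Hence it is slow.

The function $a(y)=\one_{y\cap S}-\psi'(y\cap Q)$ is non-negative and has norm at most $W$. We have
\begin{equation}\label{local}
e_c(y)=a(y)-\min\{u(y),\beta\}\,\frac b\beta,\qquad\omega_c(y)=\max\{u(y)-\beta,0\}.
\end{equation}
In particular $\|e_c(y)\|\leq2W$ and $0\leq\omega_c(y)\leq W$. If $c'$ is a child of $c$ and $y=z(c')\cap c$, then $e(z(c'))=b+e_c(y)\geq0$, so the construction can continue.

\emph{Step 2: the errors on histories.} We claim that for every block $c$,
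\begin{equation}\label{histories}
\|e(z(c))\|\leq3W\qquad\text{and}\qquad0\leq\omega(z(c))\leq3W.
\end{equation}
Take $c,c',y$ as above and let $\beta'=\|e(z(c'))\|$. By \eqref{local}, $\beta'=\beta+\|a(y)\|-\min\{u(y),\beta\}$. Thus $|\beta'-\beta|\leq W$, and
$$\beta'=\beta+\gamma+\omega_c(y),\qquad\text{where }\gamma=|y\cap S|-\eps|y|.$$
We have $\gamma\geq0$ if $\beta<2W$, and $\gamma\leq0$ if $\beta\geq2W$. This is clear when $y\subseteq B$. Otherwise $|y\cap B|\geq4C$, so $y\cap B$ contributes at least $2C$ to $\gamma$ in the first case and at most $-C$ in the second, while by \eqref{disc} the contribution of $y\cap Q$ has absolute value at most $C$. Moreover $\omega_c(y)=0$ if $\beta\geq W$. We conclude that
$$\beta+\omega_c(y)\leq\beta'\leq3W\quad\text{if }\beta<2W,\qquad\quad W\leq\beta'\leq\beta\quad\text{if }\beta\geq2W.$$
Now follow a path of blocks from the root. The value of $\beta$ starts at $0$ and never exceeds $3W$. Up to the first block with $\beta\geq W$, each increase in $\omega$ is at most the increase in $\beta$. From that block onwards $\beta$ stays at least $W$, so $\omega$ is constant. This proves \eqref{histories}.

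\emph{Step 3: the errors in general.} Let $x\in\I_D(E)$ be non-empty. The blocks meeting $x$ form a finite rooted subtree $\cT$. Call a block of $\cT$ \emph{exceptional} if it contains a maximal element of $x$ or has more than one child in $\cT$. There are at most $D$ maximal elements of $x$, and each leaf of $\cT$ contains one. So there are at most $2D$ exceptional blocks.

Any other block $c$ of $\cT$ has exactly one child $c'$ in $\cT$. Each $g\in x\cap c$ lies below a maximal element $h$ of $x$, which must belong to $c'$ or to a descendant of $c'$. Hence $g\in z(h)\cap c=z(c')\cap c$. As $z(c')\subseteq x$, we obtain $x\cap c=z(c')\cap c$, and so
$$e_c(x\cap c)=e(z(c'))-e(z(c)).$$
The non-exceptional blocks form at most $2D$ maximal paths, since each such path is followed by a different exceptional block. Along each path the sum telescopes, and by \eqref{histories} it has norm at most $6W$. Each exceptional block contributes at most $2W$. Therefore $\|e(x)\|\leq16DW$. The same argument gives $\omega(x)\leq16DW$.

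Finally, in Step 1 we have $0\leq b\leq\one_{z(c)\cap S}$, so $\psi(x)$ is supported in $x\cap S$. The slow map $\tilde\psi=\min(\psi,1)$ thus satisfies $\tilde\psi(x)\leq\one_{x\cap S}$. The functions $\one_{x\cap S}-\tilde\psi(x)$ and $\psi(x)-\tilde\psi(x)$ are the positive and negative parts of $e(x)$. Hence
$$|x\cap S|-\|\tilde\psi(x)\|\leq16DW,\qquad\eps|x|-\|\tilde\psi(x)\|\leq\omega(x)+\|e(x)\|\leq32DW,$$
and $(S,\tilde\psi)$ is the required rounding of $E$.
\end{proof}

We now iterate. As in the repeated halving argument of discrepancy theory (cf.\ \cite{LSV}), the errors form a geometric series.

\begin{thm}\label{rescaling}
Let $A_D=18D(320D^2)^D$. If $X$ is a CAT(0) cube complex of dimension at most $D$ and $\eps>0$, then there are a CAT(0) cube complex $\Xhat$ of dimension at most $D$ and a map $f:X\to\Xhat$ with $A_D$-dense image such that, for all $x,y\in X$,
$$\eps\, d(x,y)-A_D\leq d(f(x),f(y))\leq\eps\, d(x,y).$$
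If $\eps\leq\frac12$ then we may take $\Xhat=X_S$ for some $S\subseteq H$, with the quotient map satisfying $|d(\pi(x),\pi(y))-\eps\, d(x,y)|\leq A_D$ for all vertices $x,y$.
\end{thm}

\begin{proof}
Let $C=C_D$, so that $C\geq D$ and $A_D=18C$. Suppose first that $\eps\in[\frac14,\frac12]$, and let $(S,\psi)$ be a $C$-rounding of $H$. For vertices $x,y$ we have $d(x,y)=|x|+|y|-2|x\cap y|$, and likewise in $X_S$. So \eqref{disc} gives $|d(\pi(x),\pi(y))-\eps\, d(x,y)|\leq4C$.

Extend $\psi$ from the vertices over each cube of $X$ so that it is affine in each coordinate separately. The extensions agree on common faces. Each partial derivative is a convex combination of increments along edges, so has norm at most $\eps$. Thus $\psi$ is $\eps$-Lipschitz on $X$, and its values are finitely supported functions $S\to[0,1]$. Composing with the retraction of Theorem \ref{projection} for $X_S$ gives an $\eps$-Lipschitz map $f:X\to X_S$. The retraction fixes $\one_{x\cap S}$, so by \eqref{disc} we have $d(f(x),\pi(x))\leq C$ for each vertex $x$. Every point is within $D/2$ of a vertex, so for all $x,y\in X$,
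$$d(f(x),f(y))\geq\eps\, d(x,y)-6C-2\eps D\geq\eps\, d(x,y)-7C.$$

Any $\eps\leq\frac12$ is a product of numbers in $[\frac14,\frac12]$. Let $f$ be the composition of the corresponding maps and $\pi$ the composition of the quotient maps, which is again a quotient map. An error made at one stage is at least halved by each later stage. Hence $\eps\, d(x,y)-14C\leq d(f(x),f(y))\leq\eps\, d(x,y)$, and $d(f(x),\pi(x))\leq2C$ on vertices. The estimate for $\pi$ follows. Since $\pi$ is onto the vertices, the image of $f$ is $(2C+D/2)$-dense.

If $\eps>\frac12$, first subdivide $X$ so that each edge becomes $N\geq2\eps$ unit edges, and then apply the result with $\eps/N$.
\end{proof}

\section{Euclidean buildings}\label{sec:building}

In this section we embed $\I_k(P)$ in a building of dimension $k\geq1$, and use the embedding to construct covers with linear control.

Let $\F$ be a field, $\cO=\F[[t]]$ and $\K=\F((t))$, and let $e_1,\dots,e_{k+1}$ be the standard basis of $\K^{k+1}$. A \emph{lattice} is the $\cO$-span of a basis of $\K^{k+1}$. The vertex set $\cB_k$ of the Bruhat--Tits building of $SL_{k+1}(\K)$ is the set of homothety classes $[L]$ of lattices; see \cite[Section 6.9]{AB}. The edge-path distance between two classes is the difference between the largest and smallest exponents of their elementary divisors. Equivalently,
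$$d([L],[L'])=\delta(L,L')+\delta(L',L),\quad\text{where }\delta(L,L')=\min\{m\in\Z:t^mL'\subseteq L\}.$$

The following construction is suggested by the theorem of Gansner and Saks, which describes the Jordan form of a generic nilpotent operator supported on a poset in terms of families of chains \cite{Ga,BF}. We need only Dilworth's theorem.

\begin{prop}\label{lattices}
For every poset $P$ there are a field $\F$ and lattices $L_x\subseteq\K^{k+1}$, for $x\in\I_k(P)$, such that $\delta(L_x,L_y)=\hgt(y\setminus x)$ for all $x,y$. Consequently
$$\tfrac1k\, d(x,y)\leq d([L_x],[L_y])\leq d(x,y).$$
\end{prop}

\begin{proof}
Take independent indeterminates $p_{h,i}$, for $h\in P$ and $1\leq i\leq k+1$, and $q_{g,h}$, for $g<h$. Let $R$ be the polynomial ring that they generate over $\mathbb{Q}$, and let $\F$ be its field of fractions. Define vectors $v_h$ with entries in $R[t^{-1}]$ by the recursion
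$$t\,v_h=\sum_{i=1}^{k+1}p_{h,i}\,e_i+\sum_{g<h}q_{g,h}\,v_g,$$
and put
$$L_x=\cO^{k+1}+\sum_{h\in x}\F v_h.$$
As $x$ is a downset, $tL_x\subseteq L_x$. Also $L_x$ lies between $\cO^{k+1}$ and $t^{-|x|}\cO^{k+1}$, so it is a lattice.

Let $m=\hgt(y\setminus x)$. If $y'$ is obtained from $y$ by deleting the maximal elements of $y\setminus x$, which are maximal in $y$, then the recursion shows that $tL_y\subseteq L_{y'}$. After $m$ such deletions we reach $x\cap y$. Hence $t^mL_y\subseteq L_x$.

It remains to find $w\in t^{m-1}L_y$ outside $L_x$. Partition $x$ into chains $\Gamma_1,\dots,\Gamma_k$, possibly empty, and let $\Gamma_{k+1}$ be a chain of size $m$ in $y\setminus x$. If $m\geq1$, let $w=t^{m-1}v_h$, where $h$ is the top element of $\Gamma_{k+1}$. If $m=0$, let $w=t^{-1}e_{k+1}$.

Specialise the indeterminates as follows: $p_{h,i}=1$ if $h$ is the least element of $\Gamma_i$; $q_{g,h}=1$ if $g,h$ are consecutive in one of the chains; and all others are $0$. If $h$ is the $j$th element of $\Gamma_i$ then $v_h$ specialises to $t^{-j}e_i$. So $w$ specialises to $t^{-1}e_{k+1}$, while the $v_h$ with $h\in x$ specialise to distinct vectors $t^{-j}e_i$ with $i\leq k$ and $j\geq1$.

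Consider the finite matrix over $R$ whose columns list the coefficients of the negative powers of $t$ in $w$ and in the $v_h$, $h\in x$. Its specialisation has independent columns, so some minor of order $|x|+1$ is non-zero in $R$. These vectors are therefore linearly independent over $\F$ modulo $\cO^{k+1}$, and $w\notin L_x$.

The last assertion follows since $|y\setminus x|/k\leq\hgt(y\setminus x)\leq|y\setminus x|$.
\end{proof}

Taking $P=H$, $k=D$ and $\iota(x)=[L_x]$, we obtain the following.

\begin{thm}\label{building}
Let $X$ be a CAT(0) cube complex of dimension at most $D$. Then for some field $\F$ there is a map $\iota$ from the vertices of $X$ to the vertices of the Bruhat--Tits building of $SL_{D+1}(\F((t)))$ such that $\frac1D\, d(x,y)\leq d(\iota(x),\iota(y))\leq d(x,y)$.
\end{thm}

We turn to dimension. An \emph{$r$-path} in a metric space is a finite sequence of points in which consecutive points are at distance at most $r$.

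\begin{defn}[cf.\ \cite{LS,CK}]
A metric space $M$ has \emph{Assouad--Nagata dimension} at most $k$ if there is a constant $\kappa$ such that, for each $r>0$, the points of $M$ can be coloured with $k+1$ colours so that monochromatic $r$-paths have diameter at most $\kappa r$.

Give $\R^k$ the supremum norm. A map $\mu:M\to\R^k$ is \emph{$\kappa$-light} if it is $1$-Lipschitz and, for each $r>0$, every $r$-path whose image has diameter at most $r$ has diameter at most $\kappa r$. The \emph{Lipschitz dimension} of $M$ is the least $k$ for which such a map exists for some $\kappa$.
\end{defn}

Both dimensions of a Euclidean building are known to equal its rank, by work of Lang and Schlichenmaier \cite{LS} and David \cite{Da}. We need constants that are independent of the field, so we include a direct argument for $\cB_k$.

\begin{lemma}\label{light}
There is an $8k$-light map $\cB_k\to\R^k$.
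\end{lemma}

\begin{proof}
Let $V_i$ be the span of $e_1,\dots,e_i$. For a lattice $L$, the $i$th coordinates of the vectors of $L\cap V_i$ form a module $t^{-\mu_i(L)}\cO$. Choosing for each $i$ a vector of $L\cap V_i$ with $i$th coordinate $t^{-\mu_i(L)}$, we can write $L=ua\,\cO^{k+1}$, with $u$ upper unitriangular and $a=\diag(t^{-\mu_i(L)})$. Represent each vertex by its unique lattice with $\mu_{k+1}=0$, and let $\mu=(\mu_1,\dots,\mu_k)$.

For all $i$ we have $\mu_i(L')-\mu_i(L)\leq\delta(L,L')$. The case $i=k+1$ shows that $\delta\geq0$ on our representatives. Thus $\delta(L,L')\leq d([L],[L'])$, and $\mu$ is $1$-Lipschitz.

Let $L_0,\dots,L_s$ represent an $r$-path whose image has diameter at most $r$, and write $L_j=g_j\cO^{k+1}$ with $g_j=u_ja_j$ as above. Applying $g_0^{-1}$ preserves distances and the normalisation, and translates $\mu$. We may therefore assume that $g_0=1$. The entries of $a_j^{\pm1}$ then have valuation at least $-r$. So do those of $g_j^{-1}g_{j+1}$, as $\delta(L_j,L_{j+1})\leq r$. Hence the entries of
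$$u_j^{-1}u_{j+1}=a_j\,(g_j^{-1}g_{j+1})\,a_{j+1}^{-1}$$
have valuation at least $-3r$. The upper unitriangular matrices whose $(p,q)$ entry has valuation at least $-3r(q-p)$ for all $p<q$ form a group. It contains each $u_j^{-1}u_{j+1}$, so it contains $u_s$. It follows that the entries of $g_s^{\pm1}$ have valuation at least $-(3k+1)r$, whence $d([L_0],[L_s])\leq(6k+2)r\leq8kr$. The same applies to every subpath.
\end{proof}

\begin{lemma}\label{colour}
If $\mu:M\to\R^k$ is $\kappa$-light, then for each $r>0$ there is a colouring of $M$ with $k+1$ colours whose monochromatic $r$-paths have diameter at most $k\kappa r$.
\end{lemma}

\begin{proof}
The sets $J_i=[ir,(i+1)r)+(k+1)r\Z$, for $0\leq i\leq k$, are disjoint. Colour $x$ with an index $i$ such that no coordinate of $\mu(x)$ lies in $J_i$. Along an $r$-path of colour $i$, no coordinate can jump over a component of $J_i$. So the image of the path has diameter at most $kr$, and we apply lightness at scale $kr$.
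\end{proof}

Combining these lemmas with Proposition \ref{lattices} gives the following.

\begin{cor}\label{covers}
For every poset $P$ there is an $8k^2$-light map $\I_k(P)\to\R^k$. For each $r>0$ there is a colouring of $\I_k(P)$ with $k+1$ colours whose monochromatic $r$-paths have diameter at most $8k^3r$.
\end{cor}

\section{Products of trees}\label{sec:trees}

In this section we embed $\I_k(P)$ in a product of trees, by induction on $k$. Here a tree means a real tree. Complete trees are injective metric spaces \cite{Ki}: a $1$-Lipschitz map from a subset of a metric space to a complete tree extends to a $1$-Lipschitz map on the whole space.

\begin{defn}
An \emph{$(N,K)$-embedding} of a metric space is a family of $1$-Lipschitz maps $f_1,\dots,f_N$ to trees such that $d(x,y)\leq K\sum_id(f_i(x),f_i(y))$ for all $x,y$.
\end{defn}

We first consider posets of flatness at most $k-1$. For these, the complement of $\I_{k-1}(P)$ in $\I_k(P)$ falls into pieces which embed in products of spaces of smaller width.

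\begin{lemma}\label{core}
Let $k\geq2$ and let $P$ have flatness at most $k-1$.
\begin{enumerate}
\item Each finite downset $x$ of width $k$ contains a smallest downset of width $k$, which we call its \emph{core}. If $x,y\in\I_k(P)$ and $x\cap y$ has width $k$, then $x$ and $y$ have the same core.
\item The set of elements of $\I_k(P)$ with a given core embeds isometrically in an $l^1$-product $\I_{k-1}(R_1)\times\dots\times\I_{k-1}(R_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Partition $x$ into chains $\Gamma_1,\dots,\Gamma_k$. Each antichain of size $k$ in $x$ meets every chain. Let $a_i$ be the least element of $\Gamma_i$ belonging to such an antichain. If $a_i<a_j$, then an antichain of size $k$ through $a_i$ would meet $\Gamma_j$ in an element above $a_i$, which is absurd. So $a_1,\dots,a_k$ is an antichain. The downset $a$ that it generates lies in every downset of width $k$ in $x$, so it is the core. If $x\cap y$ has width $k$, its core is the core of both $x$ and $y$. This proves (1).

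For (2), let $h\in P\setminus a$. By flatness there is a least $i$ such that $a_i\not<h$, and then $h$ is incomparable with $a_i$. This partitions $P\setminus a$ into sets $R_1,\dots,R_k$. If $y\in\I_k(P)$ contains $a$, then any antichain in $y\cap R_i$ can be enlarged by $a_i$, so $y\cap R_i\in\I_{k-1}(R_i)$. The map $y\mapsto(y\cap R_i)_i$ is the required embedding.
\end{proof}

We assemble the pieces using a Whitney decomposition, in the manner of Seo's local-to-global theorem for embeddings in Euclidean space \cite{Se}.

\begin{prop}\label{flat}
Let $k\geq2$, and suppose that $\I_{k-1}(Q)$ has an $(N,K)$-embedding for every poset $Q$. If $P$ has flatness at most $k-1$, then $\I_k(P)$ has an $(N',K')$-embedding, where $N'=N+2(k+1)(kN+1)$ and $K'$ depends only on $k,N,K$.
\end{prop}

\begin{proof}
Let $Z=\I_k(P)$, $Y=\I_{k-1}(P)$ and $\rho(x)=d(x,Y)$. Take an $(N,K)$-embedding of $Y$, complete the trees, and extend to $1$-Lipschitz maps $f_1,\dots,f_N$ on $Z$.

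Put $\kappa=8k^3$. For each integer $j\geq0$, colour $Z$ by Corollary \ref{covers} with $r=2^j$. Divide $Z_j=\{x:2^j\leq\rho(x)<2^{j+1}\}$ into \emph{pieces of level $j$}, two points lying in the same piece when a monochromatic $2^j$-path in $Z_j$ joins them. The pieces of all levels partition $Z\setminus Y$. For a piece $U$ of level $j$ put
$$r_U=2^{j-2},\qquad U^+=\{x:d(x,U)\leq r_U\},\qquad b_U(x)=\max\{0,r_U-d(x,U)\}.$$
The diameter of $U$ is at most $4\kappa r_U$.

Sort the pieces into $2(k+1)$ families according to their colour and the parity of their level. Let $U,V$ be distinct pieces in one family, of levels $j\leq j'$. If $j=j'$ then $d(U,V)>2^j$. Otherwise $j'\geq j+2$, and $d(U,V)\geq2^{j'}-2^{j+1}\geq2^{j'-1}$. In both cases $d(U,V)>r_U+r_V$, so $U^+$ and $V^+$ are disjoint.

If $x\cap y\in Y$ then $d(x,y)=|x\setminus y|+|y\setminus x|\geq\rho(x)+\rho(y)$. So by Lemma \ref{core}(1), two points with $d(x,y)<\rho(x)+\rho(y)$ have width $k$ and the same core. It follows that all points of $U$, and then all points of $U^+$, have the same core. By Lemma \ref{core}(2) there is a $(kN,K)$-embedding of $U^+$, say $g_{U,l}:U^+\to T_{U,l}$ for $1\leq l\leq kN$.

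We now cut these maps off. Choose a root $o$ of $T_{U,l}$ in $g_{U,l}(U)$, and put $\Lambda=8\kappa+1$. Let $\tilde g_{U,l}(x)$ be the point of the segment $[o,g_{U,l}(x)]$ whose distance from $o$ is
$$\min\{d(o,g_{U,l}(x)),\ \Lambda b_U(x)\}.$$
Projection to a ball in a tree is $1$-Lipschitz in the point and in the radius, so $\tilde g_{U,l}$ is $(\Lambda+1)$-Lipschitz. It agrees with $g_{U,l}$ when $d(x,U)\leq r_U/2$, since then $d(o,g_{U,l}(x))\leq(4\kappa+\frac12)r_U\leq\Lambda b_U(x)$. We also let $\tilde g_{U,0}=b_U$, with values in the ray $T_{U,0}=[0,\infty)$ rooted at $0$.

For each family and each $0\leq l\leq kN$, join the trees $T_{U,l}$, for $U$ in the family, at their roots. Map $Z$ to the resulting tree by $\tilde g_{U,l}$ on each $U^+$, and send all other points to the root. If $x\in U^+$ and $y\notin U^+$ then $b_U(y)=0$, so the image of $x$ is within $\Lambda b_U(x)\leq\Lambda d(x,y)$ of the root. The map is therefore $2\Lambda$-Lipschitz. Together with the $f_i$ we now have $N'$ maps.

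Let $x,y\in Z$ with $\rho(x)\geq\rho(y)$, and let $\Sigma$ be the sum of the distances between their images under the $N'$ maps. Comparing $x,y$ with nearest points of $Y$ and using the $f_i$, we obtain
\begin{equation}\label{far}
d(x,y)\leq K\Sigma+(2+2NK)\rho(x).
\end{equation}
If $\rho(x)=0$ this suffices. Otherwise $x$ lies in a piece $U$. If $d(y,U)\leq r_U/2$ then neither point is affected by the cut-off, and $d(x,y)\leq K\Sigma$. If not, the map with $l=0$ for the family of $U$ gives $\Sigma\geq r_U/2\geq\rho(x)/16$, and \eqref{far} yields $d(x,y)\leq(K+32+32NK)\Sigma$. Dividing the metrics of the trees by $2\Lambda$ completes the proof.
\end{proof}

The hypothesis on flatness is removed using the rank function.

\begin{thm}\label{trees}
For each $k\geq1$ there are $N_k\leq10^{k-1}(k!)^2$ and $K_k$ such that $\I_k(P)$ has an $(N_k,K_k)$-embedding for every poset $P$.
\end{thm}

\begin{proof}
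The elements of $\I_1(P)$ are chains, any two of which meet in a common initial segment. They form the vertex set of a tree, so we may take $N_1=K_1=1$.

Let $k\geq2$, and let $N',K'$ be given by Proposition \ref{flat} from $N_{k-1},K_{k-1}$. Let $E$ be a parity class for the $k$-rank, and for $x\in\I_k(P)$ write $x_n=x\cap E_n$. By Lemma \ref{rank}(1), each $\I_k(E_n)$ has an $(N',K')$-embedding, say $f_{n,i}:\I_k(E_n)\to T_{n,i}$.

For each $i$ we build a tree $T_i$. For every $n\geq0$ and every sequence $(s_0,\dots,s_{n-1})$ with $s_m\in\I_k(E_m)$, take a copy of $T_{n,i}$. When $n\geq1$, attach its point $f_{n,i}(\emptyset)$ to the point $f_{n-1,i}(s_{n-1})$ of the copy indexed by $(s_0,\dots,s_{n-2})$. Define $f_i(x)$ to be the point $f_{n,i}(x_n)$ in the copy indexed by $(x_0,\dots,x_{n-1})$, where $n$ is so large that $x_m=\emptyset$ for all $m>n$. This does not depend on the choice of $n$.

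Suppose that $x\cap E\neq y\cap E$, and let $n$ be least with $x_n\neq y_n$. Then $d(f_i(x),f_i(y))$ equals
$$d(f_{n,i}(x_n),f_{n,i}(y_n))+\sum_{m>n}\Bigl(d(f_{m,i}(x_m),f_{m,i}(\emptyset))+d(f_{m,i}(y_m),f_{m,i}(\emptyset))\Bigr).$$
On the other hand $x_m$ and $y_m$ are disjoint for $m>n$, since by \eqref{past} a common element would force $x_n=y_n$. Hence
$$|(x\triangle y)\cap E|=d(x_n,y_n)+\sum_{m>n}\bigl(d(x_m,\emptyset)+d(y_m,\emptyset)\bigr).$$
Comparing term by term, each $f_i$ is $1$-Lipschitz and $|(x\triangle y)\cap E|\leq K'\sum_id(f_i(x),f_i(y))$. The two parity classes together give a $(2N',K')$-embedding of $\I_k(P)$. Finally $N_k=2N'\leq(2+4(k+1)^2)N_{k-1}\leq10k^2N_{k-1}$.
\end{proof}

\section{Median spaces}\label{sec:median}

The constants obtained so far depend only on the dimension. In this section we use this uniformity to extend the results to median spaces.

A metric space $M$ is \emph{median} if for all $x,y,z$ there is a unique point $m(x,y,z)$ lying in each of the intervals $[x,y]$, $[y,z]$, $[z,x]$, where $[x,y]=\{w:d(x,w)+d(w,y)=d(x,y)\}$. This makes $M$ a median algebra. Its \emph{rank} is the supremum of those $n$ for which it has a subalgebra isomorphic to $\{0,1\}^n$. A CAT(0) cube complex of dimension $D$ is a median space of rank $D$. We use the following standard facts, for which see \cite{Bo2,R,vdV}.
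\begin{itemize}
\item In a median algebra, finite sets generate finite subalgebras, and intervals are distributive lattices. Rank does not increase on passing to subalgebras or quotients.
\item A median metric space of rank at most $D$ with finite intervals is, as a median algebra, the vertex set of a CAT(0) cube complex of dimension at most $D$. Each hyperplane $h$ has a weight $w(h)>0$, and the distance between two points is the total weight of the hyperplanes separating them.
\item Subdividing a CAT(0) cube complex so that each hyperplane is replaced by finitely many parallel ones gives a CAT(0) cube complex of the same dimension, containing the original vertices as a subalgebra.
\end{itemize}

\begin{thm}\label{median}
Let $M$ be a median metric space of rank at most $D$.
\begin{enumerate}
\item The Assouad--Nagata and Lipschitz dimensions of $M$ are at most $D$. Both equal $D$ if $M$ is a CAT(0) cube complex of dimension $D$.
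\item $M$ has a bi-Lipschitz embedding in a product of $10^{D-1}(D!)^2$ real trees, with distortion bounded in terms of $D$.
\item If $M$ is connected then it is roughly isometric to a CAT(0) cube complex of dimension at most $D$, with constants depending only on $D$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $o\in M$. Consider pairs $\alpha=(F,\eta)$, where $F$ is a finite subalgebra containing $o$ and $0<\eta\leq1$. In the cube complex of $F$, replace each hyperplane $h$ by $\lceil n_\alpha w(h)\rceil$ parallel ones. For a sufficiently large integer $n_\alpha\geq2$ this gives a CAT(0) cube complex $X_\alpha$ of dimension at most $D$, and a median-preserving map $\phi_\alpha$ from $F$ to its vertices, with
$$|n_\alpha^{-1}d(\phi_\alpha(x),\phi_\alpha(y))-d(x,y)|\leq\eta.$$
Direct the pairs by letting $F$ increase and $\eta$ decrease. All limits will be taken along an ultrafilter containing the tails of this directed set. For each $x\in M$, the point $\phi_\alpha(x)$ is defined for almost every $\alpha$.

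For (1), let $\mu_\alpha$ be an $8D^2$-light map from the vertices of $X_\alpha$ to $\R^D$, as in Corollary \ref{covers}, translated to vanish at $\phi_\alpha(o)$. Then $\mu(x)=\lim n_\alpha^{-1}\mu_\alpha(\phi_\alpha(x))$ defines a $1$-Lipschitz map on $M$. Take an $r$-path in $M$ whose image under $\mu$ has diameter at most $r$, and let $r'>r$. For almost every $\alpha$, the map $\phi_\alpha$ takes it to an $n_\alpha r'$-path whose image under $\mu_\alpha$ has diameter at most $n_\alpha r'$. So the original path has diameter at most $8D^2r'$. Hence $\mu$ is $8D^2$-light, and with Lemma \ref{colour} this gives both upper bounds. The Assouad--Nagata dimension is at least the topological dimension \cite{LS}, and by Lemma \ref{colour} it is at most the Lipschitz dimension. So both equal $D$ when $M$ contains a solid $D$-cube.

For (2), apply Theorem \ref{trees} to the vertices of $X_\alpha$. Divide the metrics of the $N_D$ trees by $n_\alpha$, base them at the images of $o$, and take ultralimits. An ultralimit of real trees is geodesic and $0$-hyperbolic, so it is a real tree. The limit maps form an $(N_D,K_D)$-embedding of $M$.

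For (3), let $\pi_\alpha$ be the quotient map given by Theorem \ref{rescaling} for $X_\alpha$ and $\eps=1/n_\alpha$. Then
$$d'(x,y)=\lim d(\pi_\alpha\phi_\alpha(x),\pi_\alpha\phi_\alpha(y))$$
is an integer-valued pseudometric on $M$ with $|d'-d|\leq A_D+1$. The maps $\pi_\alpha\phi_\alpha$ preserve medians. So, writing $m=m(x,y,z)$, we have
$$d'(x,m)+d'(m,y)=d'(x,y),\qquad d'(m,m(x,y,z'))\leq d'(z,z').$$
By the second relation the median descends to the metric quotient $M'$ of $(M,d')$, which is thus a median algebra of rank at most $D$. The first relation, applied to all three pairs, gives $2d'(z,m)=d'(x,z)+d'(z,y)-d'(x,y)$. Hence the metric and algebraic intervals of $M'$ agree, and $M'$ is a median metric space. Its intervals are distributive lattices of finite length, as $d'$ is integer-valued, so they are finite.

Therefore $M'$ is the vertex set of a CAT(0) cube complex of dimension at most $D$ with integer weights. Replacing each hyperplane $h$ by $w(h)$ parallel ones gives a CAT(0) cube complex $\Xhat$ containing $M'$ isometrically. As $M$ is connected, any two of its points are joined by a $1$-path. So every hyperplane of $M'$ separates the images of two points with $d(x,y)\leq1$, and has weight at most $A_D+2$. It follows that $M'$ is $D(A_D+2)$-dense in $\Xhat$, and the map $M\to\Xhat$ is a rough isometry.
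\end{proof}

By the case $D=1$ of part (3), real trees may be replaced by simplicial trees if we only ask for a quasi-isometric embedding. Also, colourings at scales $r\geq1$ pull back under quasi-isometric embeddings with linear control, and in a word metric the scales $r<1$ impose no condition. This gives the following consequence for groups.

\begin{cor}
Let $G$ be a finitely generated group which embeds quasi-isometrically in a median metric space of rank $D$, for example a group acting properly and cocompactly on a CAT(0) cube complex of dimension $D$. Then $G$ has Assouad--Nagata dimension at most $D$, and embeds quasi-isometrically in a product of $10^{D-1}(D!)^2$ simplicial trees.
\end{cor}

We finish with the case of square complexes.

\begin{ex}
For $D=2$ the recursion in section \ref{sec:trees} gives $N_2=2(1+6\cdot3)=38$. So every $2$-dimensional CAT(0) cube complex has Assouad--Nagata dimension $2$, and embeds quasi-isometrically both in a building of type $\tilde A_2$ and in a product of $38$ simplicial trees. This applies to the complexes of \cite{DP}, which embed isometrically in no finite product of trees. By \cite{BBP}, the least number of trees that suffices for all square complexes is at least $3$. Its exact value remains open.
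\end{ex}

\begin{thebibliography}{99}

\bibitem{AB} P. Abramenko and K. S. Brown, \emph{Buildings: Theory and Applications}, Graduate Texts in Mathematics 248, Springer, 2008.

\bibitem{ANWZ} G. Arzhantseva, G. A. Niblo, N. Wright and J. Zhang, \emph{A characterization for asymptotic dimension growth}, Algebr. Geom. Topol. 18 (2018), 493--524.

\bibitem{BBP} S. Bader, O. Bensaid and H. Petyt, \emph{Quasiisometric embeddings of right-angled Artin groups into products}, arXiv:2610.37824. See also arXiv:2605.12300.

\bibitem{BN} O. Bensaid and T. Nguyen, \emph{Embedding products of trees into higher rank}, preprint, 2024.

\bibitem{BCGO} M. Blufstein, V. Chepoi, H. Gui and D. Osajda, \emph{Assouad--Nagata dimension of systolic complexes with almost flat intervals}, arXiv:2611.05763.

\bibitem{Bo1} B. H. Bowditch, \emph{Embedding median algebras in products of trees}, Geom. Dedicata 170 (2014), 157--176.

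\bibitem{Bo2} B. H. Bowditch, \emph{Some properties of median metric spaces}, Groups Geom. Dyn. 10 (2016), 279--317.

\bibitem{BF} T. Britz and S. Fomin, \emph{Finite posets and Ferrers shapes}, Adv. Math. 158 (2001), 86--127.

\bibitem{CK} J. Cheeger and B. Kleiner, \emph{Realization of metric spaces as inverse limits, and bilipschitz embedding in $L_1$}, Geom. Funct. Anal. 23 (2013), 96--133.

\bibitem{CH} V. Chepoi and M. F. Hagen, \emph{On embeddings of CAT(0) cube complexes into products of trees via colouring their hyperplanes}, J. Combin. Theory Ser. B 103 (2013), 428--467.

\bibitem{Da} G. C. David, \emph{On the Lipschitz dimension of Cheeger--Kleiner}, arXiv:1908.04421.

\bibitem{DP} J. Davies and H. Petyt, \emph{CAT(0) square complexes that do not embed into finite products of trees}, arXiv:2609.17285.

\bibitem{Di} R. P. Dilworth, \emph{A decomposition theorem for partially ordered sets}, Ann. of Math. 51 (1950), 161--166.

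\bibitem{FW} D. Fisher and K. Whyte, \emph{Quasi-isometric embeddings of symmetric spaces}, Geom. Topol. 22 (2018), 3049--3082.

\bibitem{Ga} E. R. Gansner, \emph{Acyclic digraphs, Young tableaux and nilpotent matrices}, SIAM J. Algebraic Discrete Methods 2 (1981), 429--440.

\bibitem{Ki} W. A. Kirk, \emph{Hyperconvexity of $\R$-trees}, Fund. Math. 156 (1998), 67--72.

\bibitem{LS} U. Lang and T. Schlichenmaier, \emph{Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not. 2005, no. 58, 3625--3655.

\bibitem{LSU} U. Lang, S. Stadler and D. Urech, \emph{Isoperimetric inequalities in Hadamard spaces of asymptotic rank two}, arXiv:2506.04882.

\bibitem{LSV} L. Lov\'asz, J. Spencer and K. Vesztergombi, \emph{Discrepancy of set-systems and matrices}, European J. Combin. 7 (1986), 151--160.

\bibitem{R} M. Roller, \emph{Poc sets, median algebras and group actions}, Habilitationsschrift, Regensburg, 1998.

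\bibitem{Se} J. Seo, \emph{A characterization of bi-Lipschitz embeddable metric spaces in terms of local bi-Lipschitz embeddability}, Math. Res. Lett. 18 (2011), 1179--1202.

\bibitem{vdV} M. van de Vel, \emph{Theory of Convex Structures}, North-Holland, 1993.

\bibitem{Wr} N. Wright, \emph{Finite asymptotic dimension for CAT(0) cube complexes}, Geom. Topol. 16 (2012), 527--554; arXiv:1004.4172.

\end{thebibliography}

\end{document}
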